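# Vector fields on highly connected manifolds: semi-characteristics, Mahowald invariants, and signature one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Atiyah proved that two independent vector fields on a closed oriented $(4n+1)$-manifold force its Kervaire semi-characteristic to vanish. For sufficiently connected manifolds we prove such a theorem in every odd dimension, with the optimal number of fields and with a converse. We then determine which numbers occur as spans of arbitrarily highly connected manifolds: they are the spans of spheres and the stems of Mahowald invariants. The construction of examples rests on a theorem of independent interest: for every $k$ there is a closed smooth $k$-connected manifold of signature one. This answers Hoekzema's question on odd Euler characteristics. We deduce that the classical divisibility theorem for the signature of a manifold with $r$ vector fields is sharp for every $r$.

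## 1. Introduction

Manifolds are smooth. In the introduction they are also closed, connected and of positive dimension. The *span* of $M^d$ is the maximal number of everywhere independent vector fields on $M$. The *stable span* $\operatorname{span}^0M$ is the largest $r$ such that $TM\oplus\mathbb R$ has $r+1$ independent sections. For odd $d$ put
$$\kappa(M)=\sum_{i\text{ even}}\dim H^i(M;\mathbb F_2)\pmod 2 .$$
For spin manifolds with $d\equiv1 \pmod 4$ this equals the real semi-characteristic [LMP]. We call $M$ *$k$-parallelizable* if $TM$ is stably trivial over the $k$-skeleton.

Our starting point is Atiyah's vanishing theorem [At], which Zhuang [Zh] extended to proper cocompact actions. It belongs to a programme going back to Hopf and Thomas [Th]: find the invariants that obstruct $r$ vector fields, and decide when they are the only obstructions. We study this question for all $r$.

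### Previous results

Write $d+1=2^j\cdot(\text{odd})$.

* Adams [Ad] proved that $\operatorname{span}S^d=8a+2^b-1$, where $j=4a+b$ and $0\le b\le3$.
* Bredon–Kosiński [BK] and Thomas proved that a stably parallelizable $M^d$ is parallelizable or has the span of $S^d$. For odd $d\ne1,3,7$ it is parallelizable exactly when $\kappa(M)=0$.
* The problem for $r\le3$ fields was solved by Atiyah and Dupont [AD, Du]. Bökstedt–Dupont–Svane [BDS] expressed the top obstruction for $r\le6$, on oriented manifolds of even dimension $d>2r$, through the Euler characteristic $\chi$ and the signature $\sigma$.
* For $j=1$ (oriented, real coefficients) and $j=2$ (spin), Eagle and Koschorke showed that the semi-characteristic decides whether the span equals $\operatorname{span}^0M$ or $\operatorname{span}S^d$; see [Ko, §20] and [Sa]. For general $j$, Frank and Thomas [FT] extended to manifolds the Steenrod–Whitehead bound. That bound has size $2^j$, whereas Adams' bound has size about $2j$.
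* If an oriented $4n$-manifold has $r$ independent fields, its signature is divisible by $b_r$, where
$$(b_1,\dots,b_8)=(2,4,8,16,16,16,16,32),\qquad b_{r+8}=16b_r .$$
This is due to Mayer, Schwarzenberger, Frank and Atiyah–Dupont; see [Ma, Th, AD].
* The Cayley plane is $7$-connected and has odd Euler characteristic. Hoekzema [Ho] asked whether an $8$-connected manifold, or even one with $w_1=\dots=w_{15}=0$, can have odd Euler characteristic. The question is restated as open in [HSV].

### New results

**Theorem A.** *For every $j\ge1$ there is a $k$ such that the following hold whenever $d+1=2^j\cdot(\mathrm{odd})$.*

1. *If $M^d$ is $k$-parallelizable and $\operatorname{span}M>\operatorname{span}S^d$, then $\kappa(M)=0$.*
2. *Let $M^d$ be $k$-connected. If $\kappa(M)=1$, then $\operatorname{span}M=\operatorname{span}S^d$. If $\kappa(M)=0$, then $\operatorname{span}M=\operatorname{span}^0M\ge2^j>\operatorname{span}S^d$.*

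The number of fields in (1) is optimal, because $\kappa(S^d)=1$.

To describe the stable span, let $\lambda$ be the Hopf line bundle. Let $P_a^b$ be the Thom spectrum of $a\lambda$ over $\mathbb RP^{b-a}$, and put
$$G_r(n)=\pi_{n-1}(P_{n-r}^\infty).$$
The standard compatible maps $S^{-1}\to P_a^\infty$ send $\alpha\in\pi_n^s$ to elements $\alpha_r\in G_r(n)$. Lin's theorem [Li] says that they induce isomorphisms
$$\pi_n^s\otimes\mathbb Z_2\;\cong\;\varprojlim_r G_r(n)\qquad(n\in\mathbb Z),\tag{1.1}$$
where $\mathbb Z_2$ denotes the $2$-adic integers. If $\alpha$ is nonzero $2$-locally, set
$$\mu(\alpha)=\max\{r:\alpha_r=0\}.$$
This is the stem of the Mahowald (root) invariant of $\alpha$. Jones [Jo] proved that $\mu(\alpha)\ge2n$. It is known [MR] that $\mu(1)=0$, $\mu(\eta)=3$, $\mu(\eta^2)=6$, and that for $i\geq 1$
$$\mu(2^i)=2i-1,\ 2i-1,\ 2i-2,\ 2i-3\quad\text{for } i\equiv0,1,2,3\pmod 4.\tag{1.2}$$

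**Theorem B.**

1. *For all $s,e\ge0$ there is a $k$ with the following property. If $M^d$ is $k$-connected and $\operatorname{span}^0M=s$, then $s=\mu(\alpha)$ for some $2$-locally nonzero $\alpha\in\pi_n^s$ with $n\equiv d\pmod{2^e}$.*
2. *Let $\alpha\in\pi_n^s$ be $2$-locally nonzero. For all $k,e$ there is a $k$-connected $M^d$ with $d\equiv n\pmod{2^e}$ and*
$$\operatorname{span}M=\operatorname{span}^0M=\mu(\alpha).$$
*If $n>0$, one can take $M$ to be an oriented boundary with $\chi(M)=0$, and with $\kappa(M)=0$ when $d$ is odd.*

So the classical invariants do not determine the span, however highly connected the manifold is. A general formula for the span would compute the stems of all Mahowald invariants at the prime $2$.

**Theorem C.** *For every $k$ there is a $k$-connected manifold of signature $1$, and hence of odd Euler characteristic. Moreover, every manifold has a Cartesian power that is unoriented bordant to a $k$-connected manifold.*

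**Corollary D.** *For all $r\ge1$ and all $k$ there is a $k$-connected manifold with $r$ independent vector fields and signature exactly $b_r$.*

**Corollary E.** *An integer is the span of a $k$-connected manifold for every $k$ if and only if it is the span of a sphere or has the form $\mu(\alpha)$. In particular, a sufficiently connected manifold with four independent vector fields has six.*

The proofs do not give explicit values for $k$ in Theorems A and B(1), or for the dimension in Theorem C.

Section 2 proves Theorem C. The idea that a highly connected bordism spectrum differs from complex bordism by only finitely many cells goes back to Hovey and Ravenel [HR]. Killing differentials by taking powers is an argument of Hopkins and Smith [HS]. We combine these ideas with a determinant construction. Sections 3–6 use the Euler class obstruction of Crabb [Cr] and Koschorke [Ko], and let the dimension converge $2$-adically.

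## 2. Highly connected manifolds of signature one

Fix $m\ge2$ with $2m-1\ge k$, and let $\mathcal W=\Omega^\infty\Sigma^{2m}MU$. This space is $(2m-1)$-connected and of finite type. By Wilson's theorem [Wi], its integral homology is free and concentrated in even degrees.

The Conner–Floyd map and the Bott map give $\Sigma^{2m}MU\to\Sigma^{2m}ku\to\Sigma^2ku$, and hence an infinite loop map $\mathcal W\to BU$. Its Thom spectrum $R$ is an $E_\infty$-ring with a ring map $f:R\to MU$.

The group $\pi_dR$ is the bordism group of $d$-manifolds with normal $\mathcal W$-structure. By surgery below the middle dimension [Kr], each class with $d\ge2k+4$ has a $k$-connected representative. It therefore suffices to study the image of $\pi_*R\to MU_*$.

Fix a prime $p$ and put $q=p^{m-1}$. Until the proof of Theorem C, spectra are $p$-localized and $H_*$ denotes mod $p$ homology.

**Lemma 2.1.** *The image of $H_*R\to H_*MU$ contains all $q$-th powers. For each $t\ge m$ it contains an indecomposable element of degree $2(p^t-1)$.*

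*Proof.* By the Thom isomorphism we may consider $H_*\mathcal W\to H_*BU=\mathbb F_p[\beta_1,\beta_2,\dots]$. A $K$-theory class lifts to $\mathcal W$ if it is the Conner–Floyd image of a class in $MU^{2m}$. For a line bundle $L$, the class $L-1$ comes from $MU^2$, and $1$ comes from $MU^{-2}(\mathrm{pt})$. So every integer combination of products of at least $m$ classes of the form $L-1$ lifts.

On $B\mathbb Z/p$ let $y=L-1$, with $L$ the standard line bundle. Since $(1+y)^p=1$, we have $py\in y^2\mathbb Z[y]$, so $qy\in y^m\mathbb Z[y]$. Thus $qy$ lifts to $\mathcal W$. Its classifying map sends the generating series of the even homology classes of $B\mathbb Z/p$ to $(\sum\beta_iz^i)^q=\sum\beta_i^qz^{iq}$. This proves the first claim.

The class $\prod_{i=1}^m(L_i-1)$ on $(\mathbb CP^\infty)^m$ also lifts. With $u_i=c_1(L_i)$, its Newton class $s_n=n!\,\mathrm{ch}_n$ is
$$\sum_{\substack{a_1+\dots+a_m=n\\ a_i>0}}\frac{n!}{a_1!\cdots a_m!}\,u_1^{a_1}\cdots u_m^{a_m}.$$
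For $n=p^t-1$ take $a_i=(p-1)p^{i-1}$ for $i<m$, and $a_m=p^t-p^{m-1}$. These numbers add without carries in base $p$, so the coefficient is nonzero mod $p$. Hence $s_n\neq0$ in $H^*(\mathcal W;\mathbb F_p)$. Since $s_n$ annihilates decomposables, the second claim follows. ∎

Put $E=R\wedge MU$. This is an $E_\infty$-ring with homotopy in even degrees. Put $\Gamma=\pi_*(MU\wedge MU)$, with left and right units $\eta_L,\eta_R$, and
$$\bar\Gamma=\Gamma/(p,\eta_RMU_{>0})=\pi_*(MU\wedge H\mathbb F_p).$$
Since $R$ has even cells, $\pi_*E\to H_*R$ is onto. So the image of $\pi_*E\to\Gamma\to\bar\Gamma$ is the subring described in Lemma 2.1.

**Proposition 2.2.** *There is an $E$-module $Q$ which, as an $R$-module, is obtained from $R$ by attaching finitely many cells of positive even dimension.*

*Proof.* Let $S=\pi_*(H\mathbb F_p\wedge MU)$, and let $\theta:\pi_*E\to S$ be induced by the Thom class of $R$. Write $h$ for the mod $p$ Hurewicz map. Choose polynomial generators $x_i\in MU_{2i}$ such that $h(x_i)\in S$ is zero when $i=p^t-1$ and is indecomposable otherwise [St]. Then $\bar S=S/(h(x_1),h(x_2),\dots)$ is polynomial, with one generator in each degree $2(p^t-1)$, $t\ge1$.

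The Thom class of the first factor gives a surjection $\Gamma\to S$, which induces a surjection $\bar\Gamma\to\bar S$. This is bijective on indecomposables in the degrees $2(p^t-1)$. By Lemma 2.1 we can therefore choose generators $c_t$ of $\bar S$ and homogeneous elements $y_{p^t-1}\in\pi_*E$ such that, in $\bar S$,
$$\theta(y_{p^t-1})=c_t^q\quad(t<m),\qquad \theta(y_{p^t-1})=c_t\quad(t\ge m).$$
For all other $i$ let $y_i=x_i$. Then
$$S/(\theta(y_1),\theta(y_2),\dots)=\mathbb F_p[c_1,\dots,c_{m-1}]/(c_1^q,\dots,c_{m-1}^q).$$
Lift the monomial basis of this algebra to a finite set $\mathcal B\subset S$ of homogeneous elements.

In $H_*E=H_*R\otimes S$ we have $h(y)\equiv1\otimes\theta(y)$ modulo $H_{>0}R$. By the graded Nakayama lemma, $\mathcal B$ generates $H_*E$ as a module over the polynomial ring $H_*R[Y_1,Y_2,\dots]$, where $Y_i$ acts by $h(y_i)$. The free module on $\mathcal B$ has the same Poincaré series as $H_*E$. So $\mathcal B$ is a basis, and the $h(y_i)$ form a regular sequence.

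Let
$$Q=\operatorname*{colim}_n\ E/y_1\wedge_E\dots\wedge_EE/y_n .$$
Then $Q$ is connective and of finite type, and $H_*Q$ is free over $H_*R$ on $\mathcal B$. Thus $\pi_*(H\mathbb F_p\wedge_RQ)$ has basis $\mathcal B$. All degrees in $\mathcal B$ are even, so $\pi_*(H\mathbb Z_{(p)}\wedge_RQ)$ is free on generators of the same degrees. Since $\pi_0R=\mathbb Z_{(p)}$, the Hurewicz theorem for connective modules gives a cell structure with one cell for each element of $\mathcal B$. Exactly one cell has dimension zero. ∎

Put $A=\pi_*(MU\wedge R)$. An element of $A$ is *primitive* if its two images in $\pi_*(MU\wedge MU\wedge R)$ agree.

**Proposition 2.3.** *If $x\in A$ is homogeneous and primitive, then some $x^{p^n}$ lies in the image of $\pi_*R\to A$.*

*Proof.* Let $i:I\to R$ be the fibre of $R\to Q$. The $R$-module $I$ has finitely many cells, all of odd dimension, and so does its $R$-linear dual $I^\vee$. Regard $i$ as an element of $\pi_0I^\vee$. Its $MU$-Hurewicz image lies in $\pi_0(E\wedge_RI^\vee)=0$.

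The nilpotence theorem [DHS] says that the kernel of the $MU$-Hurewicz map of a ring spectrum consists of nilpotent elements. Apply it to the tensor algebra $\bigvee_n(I^\vee)^{\wedge_Rn}$. We find that $I^{\wedge_Rn}\to R$ is null for some $n$, so $R$ is a retract of its cofibre. That cofibre has a finite filtration with quotients $I^{\wedge_Rl}\wedge_RQ$, which are $MU$-modules.

Let $J$ be the fibre of the unit $\mathbb S\to MU$. The spectra $X$ for which $J^{\wedge N}\wedge X\to X$ is null for some $N$ form a thick subcategory containing the $MU$-modules. Hence $J^{\wedge N}\wedge R\to R$ is null for some $N$.

Now use the Adams–Novikov spectral sequence of $R$, which comes from the tower $J^{\wedge s}\wedge R$ and is multiplicative [Ra, §2.3]. We have $x\in E_2^{0,*}$. The groups $E_2^{s,*}$ with $s>0$ are torsion, because $R\to MU\wedge R$ splits rationally. If $u\in E_r^{0,*}$, then
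$$d_r(u^{p^a})=p^au^{p^a-1}d_r(u)=0$$
for large $a$. So some $x^{p^n}$ survives to $E_{N+1}$. Its boundary in $\pi_*(J\wedge R)$ then lifts to $\pi_*(J^{\wedge(N+1)}\wedge R)$, and is therefore zero. Thus $x^{p^n}$ comes from $\pi_*R$. ∎

We next construct primitive elements. By Proposition 2.2, $V=\pi_*(MU\wedge Q)$ is a free $A$-module of finite rank $\rho=q^{m-1}$. A homogeneous $z\in\pi_*E$ acts on $Q$ by an $R$-module map, so it has a determinant
$$\det(z\mid V)\in A$$
of degree $\rho|z|$. This element is primitive. Indeed, base change of $V$ along either map $A\to\pi_*(MU\wedge MU\wedge R)$ gives $\pi_*(MU\wedge MU\wedge Q)$. So both images of the determinant equal the determinant of $z$ on that module.

Let $K$ be an algebraically closed field of characteristic $p$, and let $\varphi:MU_*\to K$ be a ring homomorphism. Let $\tilde\varphi$ be the composite $A\to\Gamma\to MU_*\to K$ induced by $f$, multiplication and $\varphi$. On the Hurewicz image of $y\in\pi_*R$ it takes the value $\varphi(f_*y)$.

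The $\rho$-dimensional space $K\otimes_AV$ is a module over the commutative ring
$$K\otimes_A\pi_*(MU\wedge R\wedge MU)=K\otimes_{MU_*}\Gamma ,$$
where $MU_*$ acts on $\Gamma$ through $\eta_L$. Its composition factors are one-dimensional. They give ring homomorphisms $\psi_1,\dots,\psi_\rho:\Gamma\to K$, independent of $z$, such that $\psi_i\eta_L=\varphi$ and
$$\tilde\varphi(\det(z\mid V))=\prod_{i=1}^\rho\psi_i\big((f\wedge1)_*z\big).\tag{2.1}$$

**Proposition 2.4.** *If $\varphi$ does not vanish on $MU_{>0}$, then $\varphi(f_*y)\ne0$ for some $y\in\pi_dR$ with $d>0$.*

*Proof.* Suppose that some $\psi_i$ kills the image of $\pi_{>0}E$. Then it kills $\eta_RMU_{>0}$, so it factors through $\bar\Gamma$. By Lemma 2.1 it kills the $q$-th power of every element of positive degree. Hence it vanishes in positive degrees, and so does $\varphi=\psi_i\eta_L$. This is a contradiction.

For each $i$, the homogeneous elements of $\pi_*E$ killed by $\psi_i$ thus generate a homogeneous prime ideal not containing $\pi_{>0}E$. By graded prime avoidance, some homogeneous $z$ of positive degree lies in none of these ideals. For this $z$ the product (2.1) is nonzero. Apply Proposition 2.3 to $\det(z\mid V)$. ∎

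**Proof of Theorem C.** Apply Proposition 2.4 to the signature mod $p$, which is nonzero on $\mathbb CP^2$. After clearing denominators, we obtain for every prime $p$ an integral class $y_p\in\pi_{>0}R$ whose signature is prime to $p$. Take $y_2$ and the $y_p$ for the finitely many primes dividing $\sigma(y_2)$. Raise them to powers having a common degree, at least $2k+4$. Their signatures have greatest common divisor $1$, so an integer combination has signature $1$. Surgery gives the required manifold, and $\chi\equiv\sigma\pmod2$.

For the second statement let $X$ be a closed manifold of positive dimension. Its square is unoriented bordant to a stably complex manifold [Mi], with class $x\in MU_*$. Take $p=2$. Let $K$ be an algebraically closed field containing the polynomial ring $MO_*$, and let $\varphi$ be the forgetful map. Its kernel is the invariant ideal $\mathfrak a=(2,x_1,x_3,x_7,\dots)$.

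Each $\psi_i$ kills $\eta_L(\mathfrak a)\Gamma=\eta_R(\mathfrak a)\Gamma$. It also kills the remaining generators $\eta_R(x_l)$, because $x_l=y_l$ acts nilpotently on $E/y_l$ and hence on $Q$. So each $\psi_i$ factors through $\bar\Gamma$.

By Lemma 2.1, choose $z\in\pi_*E$ with image $\eta_L(x)^q$ in $\bar\Gamma$. Then (2.1) equals $\varphi(x)^{q\rho}$. By Proposition 2.3, some power of $[X]\in MO_*$ comes from $\pi_*R$; clearing an odd denominator does not change the unoriented class. Take a further power and do surgery. ∎

## 3. The obstruction to $r$ vector fields

For a ring spectrum $T$ and a virtual bundle $U$ over a finite complex $X$, write $T^U(X)=[X^{-U},T]$. A vector bundle $U$ has an Euler class $e(U)\in\mathbb S^U(X)$. This class is multiplicative, and it vanishes if $U$ has a nowhere zero section. Put $a=e(\lambda)$.

Atiyah duality gives
$$\mathbb S^{n\lambda-d}(\mathbb RP^{m-1})\cong\pi_{d-1}(P_{n-m}^{n-1}).$$
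Restriction to a smaller projective space corresponds to collapsing bottom cells. The Gysin map $i_!$ of a hyperplane corresponds to adding a top cell, and $i_!i^*$ is multiplication by $a$. In particular
$$\mathbb S^{(d+l)\lambda-d}(\mathbb RP^{r+l-1})\cong G_r(d)\qquad\text{for every } l\ge1.\tag{3.1}$$
The homology of $P_{d-r}^\infty$ shows that $G_r(d)$ is finite for $r\ge2$, and is a finite $2$-group when $d-r$ is odd.

Let $B$ be the $k$-connected cover of $BO$, with $k\ge2$, and let $T$ be its Thom spectrum. A manifold has a $B$-structure exactly when it is $k$-parallelizable. The unit $\mathbb S\to T$ is an isomorphism on $\pi_i$ for $i<k$. So for $r\le k$ and $l\ge0$,
$$\mathbb S^{(d+l)\lambda-d}(\mathbb RP^{r+l-1})\xrightarrow{\ \cong\ }T^{(d+l)\lambda-d}(\mathbb RP^{r+l-1}),\tag{3.2}$$
since the Thom spectrum involved has dimension $r-1$.

Tensoring with $\lambda$ defines a map $B\wedge\mathbb RP^\infty_+\to BO$. Its source is $k$-connected, so it lifts uniquely to $B$, compatibly with Whitney sums. Thus a $B$-structure on a rank $n$ bundle $\xi$ gives a Thom isomorphism $T^{\xi\otimes\lambda}\cong T^{n\lambda}$. If the base is a closed $B$-manifold $M^d$, evaluation on its fundamental class gives
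$$\int_Me(\xi\otimes\lambda)\in T^{n\lambda-d}(\mathbb RP^{m-1}).$$
Define
$$\gamma_r(M)=\int_Me(TM\otimes\lambda)\in T^{d\lambda-d}(\mathbb RP^{r-1}),$$
$$\bar\gamma_r(M)=a\,\gamma_{r+1}(M)=\int_Me((TM\oplus\mathbb R)\otimes\lambda).$$
For $r\le k$ we regard $\bar\gamma_r(M)$ as an element of $G_r(d)$. Under (3.1) it equals $a^l\gamma_{r+l}(M)$ for every $l\ge1$.

Both classes are compatible with decreasing $r$. The class $\gamma_r$ is multiplicative under products of manifolds, and $\gamma_1=\chi$ by the Poincaré–Hopf theorem. The class $\bar\gamma_r$ is a $B$-bordism invariant, since its integrand extends over a bordism $W$ as $e(TW\otimes\lambda)$.

**Lemma 3.1.** *If $\operatorname{span}M\ge r$, then $\gamma_r(M)=0$. If $M$ is $k$-connected and $k\ge2r+2$, then*
$$\operatorname{span}M\ge r\iff\gamma_r(M)=0,\qquad\operatorname{span}^0M\ge r\iff\bar\gamma_r(M)=0.$$

*Proof.* If a rank $n$ bundle $\xi$ over $M^d$ has $m$ independent sections, then $\xi\otimes\lambda=\operatorname{Hom}(\lambda,\xi)$ has a nowhere zero section over $M\times\mathbb RP^{m-1}$. So its Euler class in $\mathbb S^{\xi\otimes\lambda}(M\times\mathbb RP^{m-1})$ vanishes. The converse holds in the metastable range, in particular when $d+2\le2(n-m)$ [Cr, Ko].

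Take $(\xi,m)=(TM,r)$ or $(TM\oplus\mathbb R,r+1)$. The range condition holds for $k$-connected $M$, because $d>k$. It remains to show that integration over $M$ is injective.

Let $D\subset M$ be an open disc. The space $(M\smallsetminus D)\times\mathbb RP^{m-1}$ has cohomological dimension at most $(d-k-1)+(m-1)<n$. So every class in $\mathbb S^{\xi\otimes\lambda}(M\times\mathbb RP^{m-1})$ comes from the relative group supported on $D$, which is $\mathbb S^{n\lambda-d}(\mathbb RP^{m-1})$. On that group, integration is the isomorphism (3.2). ∎

Let $\iota_r=\gamma_r(S^d)$, where $S^d=\partial D^{d+1}$.

**Lemma 3.2.** *Let $W^{d+1}$ be a compact $B$-manifold. Let $v$ be a vector field on $W$ with no zeros on $\partial W$ and with total index $c$. Then $\int_{\partial W}e(v^\perp\otimes\lambda)=c\,\iota_r$.*

*Proof.* Make the zeros nondegenerate and remove small discs around them. The integrand extends over the remaining manifold, so the integral equals the sum of the integrals over the small spheres. On each sphere, $v^\perp$ with its stable trivialization is the pullback of $TS^d$ under the Gauss map. The degree of that map is the local index. ∎

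Taking $W=S^{d+1}$ shows that $2\iota_r=0$ for odd $d$. Taking a gradient field on a $B$-bordism $W$ from $M$ to $M'$ gives
$$\gamma_r(M')-\gamma_r(M)=\chi(W,M)\,\iota_r.\tag{3.3}$$

**Lemma 3.3.** *For a closed connected $B$-manifold $M^d$ there is an integer $c$ such that:*

1. *$\gamma_r(M)=c\,\iota_r$ for $1\le r\le\operatorname{span}^0M$;*
2. *$\operatorname{span}M=\operatorname{span}^0M$ if $c=0$, or if $c$ is even and $d$ is odd.*

*Proof.* Let $s=\operatorname{span}^0M$ and write $TM\oplus\mathbb R\cong\xi\oplus\mathbb R^{s+1}$. This bundle has two nowhere zero sections, with complements $TM$ and $\xi\oplus\mathbb R^s$. A homotopy between them, allowed to have zeros, is a vector field on $M\times[0,1]$. Let $c$ be its total index. For $r\le s$ the Euler class of $(\xi\oplus\mathbb R^s)\otimes\lambda$ over $M\times\mathbb RP^{r-1}$ vanishes, so Lemma 3.2 gives (1).

The two sections can be made to agree outside a disc, and on the disc they differ by degree $\pm c$. Their complements therefore differ by regluing along the boundary of the disc with $\pm c\,[TS^d]\in\pi_{d-1}SO(d)$. Since $2[TS^d]=0$ for odd $d$, this proves (2). ∎

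## 4. Proof of Theorem B(1)

The group $\widetilde{KO}(\mathbb RP^r)$ is generated by $\lambda-1$ and has order dividing $2^r$, and $\widetilde{KO}(\mathbb RP^\infty)=\mathbb Z_2$. For $\delta\in\mathbb Z_2$, let $\zeta$ be a stable bundle over $\mathbb RP^\infty$ representing $\delta(\lambda-1)$. Let $Y_r$ be the Spanier–Whitehead dual of $(\mathbb RP^r)^{-\zeta-\lambda}$.

The $Y_r$ form a tower. If $d$ is an integer with $d\equiv\delta\pmod{2^r}$, then there are equivalences
$$Y_i\simeq\Sigma^{1-d}P_{d-i}^d,\qquad\text{so that}\qquad\pi_0Y_i\cong G_i(d)\qquad(i\le r),\tag{4.1}$$
compatible with the maps of the tower. For $\delta\in\mathbb Z$, the limit of the groups $\pi_0Y_r$ is given by (1.1). We need the limit for all other $\delta$.

**Lemma 4.1.** *If $\delta\notin\mathbb Z$, then $\varprojlim_r\pi_0Y_r=0$.*

*Proof.* Let $\mathcal A$ be the mod $2$ Steenrod algebra. Let $\mathcal A_n$ be the subalgebra generated by the $Sq^c$ with $c\le2^n$. Let $L$ be the $\mathcal A$-module with basis $u_i$ of degree $i$, for $i\in\mathbb Z$, and
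$$Sq^cu_i=\binom{i+\delta-1}{c}u_{i+c}.$$
If $d\equiv\delta\pmod{2^{n+1}}$, then $L\cong\Sigma^{1-d}P$ as an $\mathcal A_n$-module, where $P=\mathbb F_2[x,x^{-1}]$. We first show that $\operatorname{Tor}^{\mathcal A}_{s,t}(\mathbb F_2,L)=0$ for all $s,t$.

Let $F_l\subset P$ be the $\mathcal A_n$-submodule generated by the $x^i$ with $i<l$. By [LDMA, Lemma 1.3], $\mathcal A\otimes_{\mathcal A_n}(P/F_l)$ is a direct sum of modules $\Sigma^i\mathcal A\otimes_{\mathcal A_{n-1}}\mathbb F_2$ with $i\equiv-1\pmod{2^{n+1}}$. Since $\mathcal A_n$ is finite, $P$ and $P/F_l$ have the same $\operatorname{Tor}^{\mathcal A_n}$ in a given bidegree when $l\ll0$. By change of rings, $\operatorname{Tor}^{\mathcal A_n}_{s,t}(\mathbb F_2,L)$ is therefore a sum of groups
$$\operatorname{Tor}^{\mathcal A_{n-1}}_{s,w}(\mathbb F_2,\mathbb F_2)\qquad\text{with }w\equiv t+\delta\pmod{2^{n+1}}.$$

By the May spectral sequence, such a group vanishes unless $w$ is a sum of $s$ numbers of the form $2^a-2^b$. The set $C=\{0,1,2,4,8,\dots\}$ is compact in $\mathbb Z_2$. So the set $C_s$ of sums of $s$ differences of elements of $C$ is compact, and it consists of ordinary integers. As $t+\delta\notin\mathbb Z$, no element of $C_s$ is congruent to $t+\delta$ modulo $2^{n+1}$ once $n$ is large. Passing to the colimit over $n$ proves that the Tor groups vanish. By duality, $\operatorname{Ext}_{\mathcal A}(L,\mathbb F_2)=0$.

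By (4.1), $\operatorname{colim}_rH^*(Y_r;\mathbb F_2)=L/L_{\ge2}$. We obtain
$$\operatorname{Ext}_{\mathcal A}^{s,t}(L/L_{\ge2},\mathbb F_2)\cong\operatorname{Ext}_{\mathcal A}^{s-1,t}(L_{\ge2},\mathbb F_2),$$
which is zero when $t=s$ for degree reasons.

For a tower of bounded-below spectra of finite type there is an Adams spectral sequence with $E_2=\operatorname{Ext}_{\mathcal A}(\operatorname{colim}H^*Y_r,\mathbb F_2)$. It converges strongly to the homotopy of $\operatorname{holim}(Y_r)^\wedge_2$ [CMP, §7]. Hence $\pi_0$ of this homotopy limit is zero. It surjects onto $\varprojlim(\pi_0Y_r)^\wedge_2$. That limit equals $\varprojlim\pi_0Y_r$, because every second group in the tower is a finite $2$-group. ∎

**Proof of Theorem B(1).** Suppose the statement fails for some $s,e$. Choose counterexamples $M_i$ whose connectivities tend to infinity. After passing to a subsequence, their dimensions $d_i$ converge to some $\delta\in\mathbb Z_2$. Form the tower $Y_r$ for this $\delta$.

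For $r\ge s+2$, let $Z_r\subset\pi_0Y_r$ consist of the elements with nonzero image in $\pi_0Y_{s+1}$ and zero image in $\pi_0Y_s$. This set is finite. It is nonempty, since by Lemma 3.1 and (4.1) it contains $\bar\gamma_r(M_i)$ for large $i$. An inverse limit of nonempty finite sets is nonempty, so there is an element $z\in\varprojlim Z_r$.

Since $z\ne0$, Lemma 4.1 shows that $\delta$ is an integer $n$. By (1.1), $z$ is a $2$-adic unit times the image of some $2$-locally nonzero $\alpha\in\pi_n^s$. By the definition of $Z_r$, we have $\mu(\alpha)=s$. Also $d_i\equiv n\pmod{2^e}$ for large $i$. Such an $M_i$ is not a counterexample, which is a contradiction. ∎

## 5. Proof of Theorem A

Put $\ell=2^j$ and $m=d+1$, so that $m$ is an odd multiple of $\ell$. Cohomology has coefficients in $\mathbb F_2$.

We need three consequences of the Adem relations. First, if $n$ is an odd multiple of $2^i$ with $n>2^i$ and $i\ge1$, then
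$$Sq^n=Sq^{2^i}Sq^{n-2^i}+\sum_{c=1}^{2^{i-1}}\varepsilon_c\,Sq^{n-c}Sq^c\qquad(\varepsilon_c\in\mathbb F_2).\tag{5.1}$$
Second, for even $N>0$ and odd $c$,
$$Sq^NSq^c\in Sq^1\mathcal A+Sq^2\mathcal A.\tag{5.2}$$
This holds because $Sq^c=Sq^1Sq^{c-1}$ and $Sq^NSq^1=Sq^2Sq^{N-1}+\binom{N-2}{2}Sq^1Sq^N$. Multiplying (5.2) on the left by $Sq^1$ shows that a product of two odd squares lies in $Sq^3\mathcal A$. Third, induction on $i$ using (5.1) now gives
$$Sq^n\in\sum_{u=2}^{\ell+1}Sq^u\mathcal A\qquad\text{if $n$ is even and not divisible by $2\ell$.}\tag{5.3}$$

The next lemma is a form of the Frank–Thomas theorem [FT]. We include a proof.

**Lemma 5.1.** *If $M^d$ is closed and $4\ell$-connected, and $\operatorname{span}M\ge\ell$, then $\kappa(M)=0$.*

*Proof.* Write (5.1) for $n=m$ as $Sq^m=a_1b_1+a_2b_2$. Here $a_1=Sq^\ell$ and $b_1=Sq^{m-\ell}$, while $a_2$ is the row $(\varepsilon_cSq^{m-c})$ and $b_2$ is the column $(Sq^c)$, for $1\le c\le\ell/2$.

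Factor $a_2=a_2'g$, where the entries of $a_2'$ are squares $Sq^u$ with $1\le u\le\ell+1$. To do this, use (5.3) for even $c$, and $Sq^{m-c}=Sq^1Sq^{m-c-1}$ for odd $c$.

Let $K_n=K(\mathbb F_2,n)$. Choose a nullhomotopy $h$ of $a_1b_1+a_2b_2:K_d\to K_{2d+1}$. With the factorization $a_1b_1+a_2'(gb_2)$, it defines a secondary operation $\Phi$ from degree $d$ to degree $2d$. Brown and Peterson [BP] showed that an operation coming from a factorization of $Sq^{d+1}$ satisfies
$$\Phi(x+y)=\Phi(x)+\Phi(y)+xy.\tag{5.4}$$
This holds for every $h$, since changing $h$ adds an additive primary operation.

*Step 1: $\Phi$ is defined and single-valued on $H^d(M\times M)$.* The groups $H^{2d-u}(M\times M)$ vanish for $1\le u\le\ell+1$, so there is no indeterminacy. For $x\in H^d(M\times M)$, the component of $(b_1x,gb_2x)$ paired with $Sq^u$ has degree $2d+1-u$. It is therefore zero for $u\ge2$. For $u=1$ it is zero by (5.2).

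*Step 2: the value on the diagonal class $\Delta$.* Choose a homogeneous basis $x_i$ of $H^{<d/2}(M)$, with dual basis $x_i'$. Put $x=\sum x_i\times x_i'$, and let $t$ interchange the factors. Then $\Delta=x+t^*x$. Since $t^*$ is the identity in the top degree, (5.4) gives
$$\langle\Phi(\Delta),[M\times M]\rangle=\langle x\cdot t^*x,[M\times M]\rangle=\dim H^{<d/2}(M)=\kappa(M)\pmod 2.$$

*Step 3: this value is zero.* The class $\Delta$ is pulled back from the Thom class $U$ of $TM$. So it suffices to find one $h$ with $0\in\Phi(U)$. Write $TM=\xi\oplus\mathbb R^\ell$. Then $U$ is the $\ell$-fold suspension of the Thom class $U':M^\xi\to K_{d-\ell}$, and $b_2U'=0$ by connectivity.

By instability, $\Omega^\ell b_1$ is null because $m-\ell>d-\ell$. Likewise $\Omega^\ell a_2$ is null because $m-c>d-\ell+c$. Nullhomotopies of these two maps give a nullhomotopy $h_0$ of $\Omega^\ell(a_1b_1+a_2b_2)$. The secondary composition with $U'$ formed using $h_0$ contains zero. In the first summand, use the chosen nullhomotopy of $\Omega^\ell b_1$ on both cones. In the second, the nullhomotopy of $\Omega^\ell a_2$ contracts the whole composition.

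The nullhomotopies $h_0$ and $\Omega^\ell h$ differ by a class $\vartheta\in H^{2d-\ell}(K_{d-\ell})$. Hence $\Sigma^\ell\vartheta(U')\in\Phi(U)$. By Serre's computation of $H^*K_{d-\ell}$, the class $\vartheta$ is a stable primary operation plus decomposables. After changing $h$ by that primary operation, we may assume that $\vartheta$ is decomposable. But all products in $\tilde H^*(M^\xi)$ vanish, since $(U')^2=w_{d-\ell}(\xi)U'$ and $H^{d-\ell}(M)=0$. So $0\in\Phi(U)$. ∎

**Proof of Theorem A.** Choose $k_0\ge4\ell$ so that Theorem B(1) holds with $e=j+1$ for all $s<\ell$. If $n\ge0$ and $n\equiv d\pmod{2\ell}$, then $n\ge\ell-1$. Jones' inequality then gives $\mu(\alpha)\ge2\ell-2\ge\ell$ for $\alpha\in\pi_n^s$. Hence every closed $k_0$-connected $d$-manifold has stable span at least $\ell$.

Put $k=2k_0+4$. If $d\le k$, part (2) is vacuous. Part (1) then follows from [BK], because $M$ is stably parallelizable. So assume $d>k$, and apply Section 3 with the $k_0$-connected cover $B$. Lemmas 3.1 and 5.1, applied to $S^d$, show that $\operatorname{span}S^d<\ell$ and that $\iota_\ell$ has order exactly $2$. We claim that every closed $B$-manifold $M^d$ satisfies
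$$\gamma_\ell(M)=\kappa(M)\,\iota_\ell.\tag{5.5}$$

First let $M$ be $k_0$-connected. By Lemma 3.3, $\gamma_\ell(M)$ is $0$ or $\iota_\ell$. If it is $0$, then $\kappa(M)=0$ by Lemmas 3.1 and 5.1. If it is $\iota_\ell$, let
$$M'=M\,\#\,(S^{(d-1)/2}\times S^{(d+1)/2}).$$
This $k_0$-connected manifold is obtained from $M$ by one surgery, so $\gamma_\ell(M')=0$ by (3.3). Then $\kappa(M')=0$, and therefore $\kappa(M)=1$.

In general, choose a $B$-bordism $W$ from $M$ to a $k_0$-connected $M'$. The exact sequence of $(W,\partial W)$ and Poincaré duality give
$$\kappa(M)+\kappa(M')\equiv\chi(W)+\operatorname{rank}\big(\text{cup form on }H^{m/2}(W,\partial W)\big)\pmod2.$$
The Wu classes of $W$ vanish in degrees $1,\dots,\ell+1$. By (5.3), or because odd squares lie in $Sq^1\mathcal A$, the operation $Sq^{m/2}$ into $H^m(W,\partial W)$ is zero. So the cup form is alternating and has even rank. Since $\chi(M)=0$, equation (3.3) now proves (5.5).

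Restricting (5.5) gives $\gamma_r(M)=\kappa(M)\iota_r$ for all $r\le\ell$. For $r=\operatorname{span}S^d+1$ we have $\iota_r\ne0$ by Lemma 3.1. This proves (1).

Now let $M$ be $k$-connected. If $\kappa(M)=1$, then $M$ and $S^d$ have the same obstructions for $r\le\ell$, and hence the same span. If $\kappa(M)=0$, then the integer $c$ of Lemma 3.3 is even by (5.5). So $\operatorname{span}M=\operatorname{span}^0M\ge\ell$. This proves (2). ∎

## 6. Realizing Mahowald invariants

**Proof of Theorem B(2).** We may increase $e$ and $k$. Assume that $2^e>n+1$ and $k\ge2\mu(\alpha)+4$. If $n$ is odd, assume also that $k$ is large enough for Theorem A with $j$ the $2$-adic valuation of $n+1$.

By Theorem C there is a $k$-connected manifold $N$ of signature $1$. Replacing $N$ by a power, assume that its dimension $D$ is divisible by $2^e$ and is at least $2k+4$. Let $F^n$ be a stably framed manifold representing $\alpha$. Let $M$ be a $k$-connected manifold $B$-bordant to $N\times F$, and put $d=D+n$.

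Choose $l\ge1$ so that the framing trivializes $TF\oplus\mathbb R^l$. Then
$$a^l\gamma_{r+l}(F)=\int_Fa^{n+l}=a^{n+l}\alpha.$$
Under Atiyah duality, the powers of $a$ are the standard maps from $S^{-1}$ to the stunted projective spectra. So this class is $\alpha_r\in G_r(n)$. By bordism invariance and multiplicativity, for $r\le k$,
$$\bar\gamma_r(M)=\pm\,\gamma_{r+l}(N)\cdot\alpha_r.\tag{6.1}$$

The class $\gamma_{r+l}(N)$ restricts at a point to the odd integer $\chi(N)$. By induction over the cells of $\mathbb RP^{r+l-1}$, multiplication by it is a $2$-local isomorphism on twisted $T$-cohomology. In particular it is a $2$-local isomorphism $G_r(n)\to G_r(d)$.

The element $\alpha_r$ is $2$-primary torsion, since it comes from $\alpha_{r+1}$ and one of $G_r(n)$, $G_{r+1}(n)$ is a finite $2$-group. Hence (6.1) vanishes exactly when $\alpha_r$ does. Lemma 3.1 gives
$$\operatorname{span}^0M=\mu(\alpha).$$

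This equality persists under connected sum with products of two spheres of dimensions greater than $k$, since that changes neither the bordism class nor the $k$-connectivity. We use such sums to make the span equal to the stable span.

* If $\mu(\alpha)=0$, the two are already equal.
* If $d$ is odd, arrange that $\kappa(M)=0$ and apply Theorem A(2).
* If $d$ is even and $\mu(\alpha)\ge1$, then $\chi(M)=2c$ by Lemma 3.3 with $r=1$. The connected sums can change $\chi$ by $2$ or by $-2$, so we can arrange $\chi(M)=0$. Then $c=0$, and Lemma 3.3(2) applies.

If $n>0$, then $\mu(\alpha)>0$, so we are in one of the last two cases. Also $F$ is an oriented boundary, and hence so is $M$. ∎

**Proof of Corollary D.** By (1.2), $b_r$ is the least power $2^i$ with $\mu(2^i)\ge r$. Apply the preceding construction to $\alpha=b_r\in\pi_0^s$. The resulting manifold has span $\mu(b_r)\ge r$. It is bordant to $b_r$ copies of $N$, so its signature is $b_r$. ∎

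**Proof of Corollary E.** Each $\mu(\alpha)$ occurs by Theorem B(2). Each span of a sphere occurs for spheres of arbitrarily large dimension.

Conversely, fix $s$, and let $M^d$ be a sufficiently connected manifold with span $s$. If $\operatorname{span}^0M=s$, apply Theorem B(1). Otherwise Lemmas 3.1 and 3.3 give $\gamma_{s+1}(M)=c\,\iota_{s+1}\ne0$. If $d$ is even, then $\chi(M)=2c\ne0$, so $s=0$. If $d$ is odd, then $c$ is odd. So $\iota_{s+1}\ne0$ and $\iota_s=\gamma_s(M)=0$, which means $s=\operatorname{span}S^d$.

Finally, no sphere has span $4$ or $5$. If $\mu(\alpha)\le5$, then $n\le2$ by Jones' inequality, and the values listed in Section 1 exclude $4$ and $5$. ∎
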